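\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ord}{ord}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Slice cells and the Segal and Sullivan conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

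\begin{abstract}
Let $G$ be a finite $p$-group. We measure by an error function how far the homology of a $G$-spectrum is from being a wedge of regular slice cells. The Segal conjecture holds for every finite type $G$-spectrum with error $o(\log n)$, and it can fail when the error is $O(\log n)$. Allowing an error makes this class of spectra closed under orbits by a central subgroup. The proof is therefore a direct induction on the order of $G$, and it gives a new deduction of Carlsson's theorem from the case of the group of order $p$. Unstably the threshold is higher: the generalized Sullivan conjecture holds for all finite type $G$-spaces, of any dimension, with error $o(n)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Hill's primer \cite{Primer} asks how the slice tower of Hill--Hopkins--Ravenel \cite{HHR} is related to the Postnikov tower. It suggests that the slice tower is assembled from the Postnikov towers of the geometric fixed points, each dilated by the order of the subgroup. The picture is exact on the regular representation spheres, since the $K$-fixed points of $S^{n\rho_G}$ have dimension $n|G|/|K|$.

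One can also compare the limits of the towers. The slice tower converges to $X$, while the underlying Postnikov tower, with its $G$-action, converges to $F(EG_+,X)$. We call $X$ \emph{cofree} if $X\to F(EG_+,X)$ is a $p$-adic equivalence. That the sphere is cofree is the Segal conjecture. We will show that $X$ is cofree as soon as the dilation picture is accurate enough in homology. Write $H$ for the Eilenberg--Mac Lane spectrum of the constant Mackey functor $\underline{\F}_p$.

\begin{defn}
A \emph{block decomposition} of a $G$-spectrum $X$ of finite type is an equivalence of $H$-modules
\[
H\wedge X\simeq\bigvee_\alpha H\wedge S^{n_\alpha\rho_G}\wedge Y_\alpha,
\]
where the $Y_\alpha$ are finite based $G$-CW complexes and only finitely many of the integers $n_\alpha$ lie below any given bound. Its \emph{error} is
\[
c(n)=\max\big(\{0\}\cup\{\dim Y_\alpha\mid n_\alpha\leq n\}\big).
\]
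We say $X$ is \emph{nearly pure} if it has a block decomposition with error $o(\log n)$, and \emph{asymptotically pure} if it has one with error $o(n)$. A $G$-space $Y$ has these properties if $\Sigma^\infty Y_+$ does.
\end{defn}

Our two main results are the following, in which $G$ is any finite $p$-group.

\begin{theorem}\label{thm:A}
Every nearly pure $G$-spectrum is cofree. For every non-trivial $2$-group $G$, there is a $G$-spectrum with error $O(\log n)$ which is not cofree.
\end{theorem}

\begin{theorem}\label{thm:B}
If $Y$ is an asymptotically pure $G$-CW complex with finitely many cells in each dimension, then $(Y^G)^\wedge_p\to (Y^\wedge_p)^{hG}$ is a weak equivalence.
\end{theorem}

The Segal conjecture for $C_p$ is due to Lin \cite{Lin} and Gunawardena \cite{Gun}. Ravenel \cite{Rav} reached the cyclic $p$-groups by induction, and B\"okstedt, Bruner, Lun\o e-Nielsen and Rognes \cite{BBLR} extended that induction to general bounded below spectra of finite type. Beyond the cyclic groups, the usual route is the calculation of Adams--Gunawardena--Miller for elementary abelian groups \cite{AGM} followed by Carlsson's induction \cite{Car}.

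Several families of infinite complexes are also known to be cofree. For norms from the trivial group, this was shown by Lun\o e-Nielsen--Rognes \cite{LNR} and Nikolaus--Scholze \cite{NS} for $C_p$, and by Bergsaker--Rognes \cite{BR} and Nikolaus \cite{Nik} in general. Hu--Kriz \cite{HK} and Carrick \cite{Carrick} treated Real bordism and its norms to cyclic $2$-groups. Burklund and Subramanian \cite{BS}, \cite{Sub} treated a class of trivial actions.

Theorem~\ref{thm:A} contains the finite type results for norms and for Real bordism, together with Carlsson's theorem for $p$-groups. The only case of the Segal conjecture used in its proof is that of Lin and Gunawardena. In particular, we get an independent proof that $N_e^GH\F_p$ is cofree. This is the one deep input to \cite{Nik}, where the hope for an independent proof is expressed. Theorem~\ref{thm:B} extends the generalized Sullivan conjecture for finite complexes \cite{Miller}, \cite{CarSul}, \cite{DMN}, \cite{Lannes}, and it relies on Lannes' work.

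The argument has two ingredients.
\begin{enumerate}
\item The equivariant classifying space of a central subgroup of order $p$ has a block decomposition with bounded error. Its blocks are lens spaces rather than slice cells, which is why the induction needs an error term.
\item Localized Borel cohomology for $C_p$ carries an action of a formal torus. A class can have unwanted weights only at the cost of a logarithmic error.
\end{enumerate}
We collect the formal properties of block decompositions in \S\ref{sec:Basic}. The two ingredients are established in \S\ref{sec:Orbits} and \S\ref{sec:Weights}, which can be read independently. We prove Theorem~\ref{thm:A} in \S\ref{sec:Segal} and Theorem~\ref{thm:B} in \S\ref{sec:Sullivan}. Some questions we could not answer are in \S\ref{sec:Questions}.

\subsection{Notation}
The group $G$ is always a finite $p$-group, and $\rho_G$ is its real regular representation. Spectra are genuine and $p$-local, and (co)homology has coefficients in $\F_p$. We write $H_G$ for $H$ when the group needs to be displayed. It is a commutative $G$-ring spectrum \cite{Ull}.

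A $G$-spectrum has \emph{finite type} if it has a CW structure with finite skeleta $X^{(k)}$. Equivalently, each $\Phi^KX$ is bounded below with finitely generated $\Z_{(p)}$-homology groups. We write $S(V)$ for the unit sphere of a representation $V$.

\section{Basic properties of block decompositions}\label{sec:Basic}

We begin with examples.

\begin{example}
A spectrum $S^{n\rho_G}\wedge Y$, with $Y$ a finite complex, has a single block. For the trivial group, every spectrum of finite type has a block decomposition with error zero.
\end{example}

\begin{example}\label{ex:pure}
Writing $k=n[G:K]+k'$ with $0\leq k'<[G:K]$, we have
\[
G_+\wedge_K S^{k\rho_K}\simeq S^{n\rho_G}\wedge(G_+\wedge_KS^{k'\rho_K}).
\]
Hence a finite type spectrum whose homology is a wedge of regular slice cells has bounded error. This is homological purity in the sense of \cite{Free}. It holds for $MU_\R$ and $BP_\R$, for conjugation spaces of finite type \cite{PRS}, and for the connected Real Wilson spaces \cite{HH}.
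\end{example}

We need three standard facts about $H$.

\begin{lemma}\label{lem:H}\mbox{}
\begin{enumerate}
\item If $E$ is a connective $G$-spectrum, then restriction identifies $[E,H]^G$ with the invariant classes in the underlying group $H^0(E)$.
\item If $N\lhd G$, then there is a map of commutative rings $\Phi^NH_G\to H_{G/N}$.
\item Put $\Psi^KL=H\F_p\wedge_{\Phi^KH}\Phi^KL$ for an $H$-module $L$. A map of bounded below $H$-modules is an equivalence if it is one after applying every $\Psi^K$.
\end{enumerate}
\end{lemma}
\begin{proof}
The constant Mackey functor is the value on $\F_p$ of the right adjoint to evaluation at $G/e$, which gives (1). Transfers from proper subgroups vanish in $\underline{\F}_p$. Hence the connective ring $\Phi^NH_G$ has $\underline\pi_0=\underline{\F}_p$, and Postnikov truncation gives (2). Base change to $\pi_0$ detects equivalences of bounded below modules, and the functors $\Phi^K$ jointly detect equivalences, so (3) follows.
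\end{proof}

Note that $\Psi^K(H\wedge X)=H\F_p\wedge\Phi^KX$.

\begin{prop}\label{prop:closure}
Nearly pure spectra are closed under restriction, induction, smash products, norms, and the functors $\Phi^N$ for $N\lhd G$. The same holds for asymptotically pure spectra.
\end{prop}
\begin{proof}
All these operations preserve finite type, as one sees on geometric fixed points. We check that each produces a block decomposition with error at most $C(c(Cn+C)+1)$ for some constant $C$, where $c$ bounds the errors of the inputs.

Restriction takes $\rho_G$ to $[G:K]\rho_K$. For induction we rewrite each block as in Example~\ref{ex:pure}. Under smash products the indices $n_\alpha$ add and the dimensions add, and this suffices since the indices are bounded below. For $\Phi^N$, base change along Lemma~\ref{lem:H}(2) gives
\[
H_{G/N}\wedge\Phi^NX\simeq\bigvee_\alpha H_{G/N}\wedge S^{n_\alpha\rho_{G/N}}\wedge Y_\alpha^N.
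\]

For norms, we have $H\wedge N_K^GX\simeq H\wedge_{N_K^GH}N_K^G(H\wedge X)$, so we may replace $X$ by $\bigvee S^{n_\alpha\rho_K}\wedge Y_\alpha$. The distributive law \cite{HHR} writes the norm of this wedge as a wedge indexed by the orbits of functions $f$ from $G/K$ to the set of blocks. If $J$ is the stabilizer of $f$, then the corresponding summand is
\[
G_+\wedge_J\Big(S^{V_f}\wedge\bigwedge_{gK}Y_{f(gK)}\Big).
\]
Here $V_f$ is the virtual permutation representation in which $g\in G$ has multiplicity $n_{f(gK)}$. Since $J$ acts freely on $G$, this is a multiple of $\rho_J$, of dimension $|K|\sum n_{f(gK)}$. The other factor is a finite $J$-complex of dimension at most $\sum\dim Y_{f(gK)}$. We finish as for induction.
\end{proof}

\section{Orbits and lens spaces}\label{sec:Orbits}

Fix a central subgroup $Z\subset G$ of order $p$. Put $Q=G/Z$, $q=|Q|$ and $\rho=\rho_Q$. Let $\cF$ be the family of subgroups which meet $Z$ trivially; it is the family $\cF[Z]$ used for pullbacks in \cite{Primer}. We have a cofiber sequence of $Q$-spectra
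\begin{equation}\label{eq:sep}
(E\cF_+\wedge X)^Z\to X^Z\to\Phi^ZX,
\end{equation}
and the Adams isomorphism \cite{LMS} identifies the first term with the $Z$-orbits of $E\cF_+\wedge X$. The last term is covered by Proposition~\ref{prop:closure}. We now deal with the first.

\subsection{The homology of the classifying space}
Let $\chi$ be a faithful complex character of $Z$, and let $W$ be the induced representation of $G$. The group $Z$ acts freely on $S(W)$, and $W$ restricts on each $K\in\cF$ to $q/|K|$ copies of $\C[K]$. Thus $S(\infty W)$ is a model for $E\cF$. Consider the $Q$-spaces
\[
B=S(\infty W)/Z\quad\text{and}\quad L_m=S(mW)/Z.
\]
Let $\bar K\subset Q$, and put $a=q/|\bar K|$, a power of $p$. The components of $B^{\bar K}$ are indexed by the subgroups $K\in\cF$ with image $\bar K$. The component indexed by $K$ is $S(\infty W^K)/Z\simeq BZ$, and it meets $L_m$ in a lens space of dimension $2ma-1$.

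We will multiply the homology of $L_1$ by classes coming from the split extension $Z\times Q$. This is an equivariant form of the argument of Broto--Henn \cite{BH} for Duflot's theorem \cite{Duflot}. Let $W_0=\chi\otimes\C[Q]$, and for $j\geq1$ put
\[
L_j^0=S(jW_0)/Z\quad\text{and}\quad C_j=(S(jW_0)*Z)/Z.
\]
Then $C_j$ is the mapping cone of the $p$-fold covering $S(j\C[Q])\to L_j^0$, so $C_j/L_j^0=S^{2j\rho}$.

\begin{lemma}\label{lem:sigma}
There is a $Q$-map $\sigma_j\colon S^{2j\rho}\to H\wedge C_{j+}$ which lifts the unit map $S^{2j\rho}\to H\wedge S^{2j\rho}$.
\end{lemma}
\begin{proof}
The obstruction is a map $S^{2j\rho-1}\to H\wedge L^0_{j+}$. By Atiyah duality, it is an element of $[E,H]^Q$, where $E$ is the Thom spectrum over $L_j^0$ of $2j\rho-1-TL_j^0$. At a point with stabilizer $\bar K$, the representation $TL_j^0\oplus\R$ is $j\C[Q]$ twisted by a character of $\bar K$. It is therefore isomorphic to $2j\rho$. Hence $E$ is built from cells $Q/\bar K_+\wedge S^i$ with $i\geq0$, and it is connective. By Lemma~\ref{lem:H}(1), the obstruction is detected non-equivariantly. There it is the degree of a $p$-fold covering, which is zero in $\F_p$.
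\end{proof}

\begin{theorem}\label{thm:split}
For every $m\geq1$, the inclusion of $L_m$ extends to an equivalence of $H_Q$-modules
\[
(H\wedge L_{m+})\vee\bigvee_{j\geq m}H\wedge S^{2j\rho}\wedge L_{1+}\xrightarrow{\ \simeq\ }H\wedge B_+.
\]
\end{theorem}
\begin{proof}
The balanced product $(S(jW_0)*Z)\times_ZS(\infty W)$ is a $G$-space on which $Z$ acts freely, where $G$ acts on the first factor through $Q$. It therefore maps to $E\cF$, and passing to orbits gives a $Q$-map $\mu\colon C_j\times B\to B$. On the $j$th summand we use $\sigma_j$, the inclusion of $L_1$, and $\mu$.

By Lemma~\ref{lem:H}(3), it suffices to check that the resulting map is an equivalence after applying each $\Psi^{\bar K}$. Let $\gamma_i$ be the standard generator of $H_i(BZ)$. One component of $C_j^{\bar K}$ is $(S(jW_0^{\bar K})*Z)/Z$, which is the $2ja$-skeleton of $BZ$. The others are lens spaces of dimension $2ja-1$. Hence $\Psi^{\bar K}\sigma_j$ is a unit multiple of the class $\gamma_{2ja}$ on the first component.

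On the product of this component with any component of $B^{\bar K}$, the map $\mu$ classifies the tensor product of principal $Z$-bundles. It thus induces the Pontryagin product. For $0\leq i<2a$, we have
\[
\gamma_{2ja}\gamma_i=\binom{ja+\lfloor i/2\rfloor}{ja}\gamma_{2ja+i}=\gamma_{2ja+i},
\]
since $a$ is a power of $p$. So on each component of $B^{\bar K}$, the $j$th summand maps isomorphically onto the homology in degrees $2ja\leq *<2(j+1)a$. The first summand accounts for the degrees below $2ma$.
\end{proof}

\subsection{Orbits of nearly pure spectra}
On $E\cF$, the regular representations of $G$ and $Q$ are related by a Thom isomorphism.

\begin{lemma}\label{lem:Thom}
For all $n\in\Z$, there is an equivalence of $H_G$-modules
\[
E\cF_+\wedge H\wedge S^{n\rho_G}\simeq E\cF_+\wedge H\wedge S^{pn\rho}.
\]
\end{lemma}
\begin{proof}
The virtual representation $V=n\rho_G-pn\rho$ restricts to zero on each $K\in\cF$. Hence $E=E\cF_+\wedge S^V$ is connective, and its underlying spectrum is $S^0$. The $p$-group $G$ acts trivially on $H^0(E)=\F_p$, so Lemma~\ref{lem:H}(1) gives a map $E\to H$ extending a generator. Its $H$-linear extension is a unit of $\F_p$ after restriction to any $K\in\cF$. It therefore becomes an equivalence after smashing with $E\cF_+$.
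\end{proof}

\begin{theorem}\label{thm:orbits}
If $X$ is a nearly pure $G$-spectrum, then $(E\cF_+\wedge X)^Z$ is a nearly pure $Q$-spectrum.
\end{theorem}
\begin{proof}
The spectrum $E\cF_+\wedge X$ has a finite type cell structure with stabilizers in $\cF$. The Adams isomorphism turns its cells into cells for $Q$, so $(E\cF_+\wedge X)^Z$ has finite type.

The ring map from the inflation of $H_Q$ to $H_G$ is an equivalence on each $K\in\cF$. The projection formula, Lemma~\ref{lem:Thom} and the Adams isomorphism then give equivalences of $H_Q$-modules
\[
H_Q\wedge(E\cF_+\wedge X)^Z\simeq(E\cF_+\wedge H_G\wedge X)^Z
\simeq\bigvee_\alpha H_Q\wedge S^{pn_\alpha\rho}\wedge(E\cF_+\wedge Y_\alpha)/Z.
\]
It is now enough to prove the following. If $Y$ is a finite based $G$-complex of dimension $d$, then $(E\cF_+\wedge Y)/Z$ has a block decomposition with indices at least $-1$ and complexes of dimension at most $(2q+1)(d+2)$.

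The group $Z$ acts freely on $Y/Y^Z$ away from the base point. So with $D=(Y/Y^Z)/Z$, we have a cofiber sequence of $Q$-spaces
\[
Y^Z\wedge B_+\to(E\cF_+\wedge Y)/Z\to D\xrightarrow{\ \delta\ }\Sigma Y^Z\wedge B_+.
\]
Take $m=d+1$. Up to equivalence, $B$ is obtained from $L_m$ by attaching cells of dimension at least $2m$. As $\dim D\leq d$, the map $\delta$ factors through a cellular map $\delta'\colon D\to\Sigma Y^Z\wedge L_{m+}$. The cofiber $D'$ of $\delta'$ is a finite complex of dimension at most $d+2mq$. By Theorem~\ref{thm:split},
\[
H\wedge(E\cF_+\wedge Y)/Z\simeq(H\wedge\Sigma^{-1}D')\vee\bigvee_{j\geq m}H\wedge S^{2j\rho}\wedge Y^Z\wedge L_{1+}.
\]
Finally, $\Sigma^{-1}D'=S^{-\rho}\wedge(S^{\rho-1}\wedge D')$, and $\rho-1$ is an honest representation.
\end{proof}

\section{Weights of modules over the Steenrod algebra}\label{sec:Weights}

This section is purely algebraic. Let $\cA$ be the Steenrod algebra. For $p=2$, put $e=1$, $\cP=\cA$ and $P^i=Sq^i$. For $p$ odd, put $e=2$, and let $\cP$ be the subalgebra generated by the $P^i$. The Milnor basis element $P(I)$ of $\cP$, for $I=(i_1,i_2,\dots)$, has degree $e|I|$, where $|I|=\sum i_\nu(p^\nu-1)$.

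Let $\K=\F_p[t^{\pm1}]$, with $|t|=e$ and $P^1t=t^p$. The Tate cohomology of $C_p$ is $\K$ for $p=2$ and $E(u)\otimes\K$ for $p$ odd, with $|u|=1$ and $\beta u=t$. Let $\cR$ be the graded algebra generated by $\cP$ and $\K$ subject to the Cartan formula. Its degree zero part $\cR_0$ has the basis $t^{-|I|}P(I)$.

A bounded below $\cP$-module $N$ gives an $\cR$-module $N\hot\K$, with degree $k$ part
\[
(N\hot\K)^k=\prod_{m\equiv k\ (e)}N^m\otimes t^{(k-m)/e}.
\]
We often suppress the powers of $t$. The \emph{order} $\ord y$ of an element is the least $m$ for which its component in $N^m$ is non-zero, with $\ord0=\infty$.

\subsection{A hidden torus}
Let $\Lambda$ run over the finite local commutative $\F_p$-algebras with residue field $\F_p$. Let $\Gamma(\Lambda)$ be the group of additive polynomials $f(x)=\sum f_\nu x^{p^\nu}$ over $\Lambda$ which reduce to $x$. We use the product $fg=g\circ f$, so that substitution is a left action. Three subgroups will appear:
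\begin{itemize}
\item $\Gamma_1$, defined by $f_0=1$;
\item the torus of scalars $\lambda=1+\tau$;
\item $\Gamma^*$, defined by $f(1)=1$.
\end{itemize}
Each of these groups has free coordinates, which are nilpotent and almost all zero. So each has an algebra of distributions, with basis dual to the monomials in the coordinates.

By Milnor's theorem \cite{Milnor}, the distribution algebra of $\Gamma_1$ is $\cP$, with $g=x+\sum a_\nu x^{p^\nu}$ acting as $\sum a^IP(I)$. By Mahler's theorem, that of the torus is the ring $\cC$ of locally constant functions $\Z_p\to\F_p$, with $\lambda$ acting as the function
\[
\theta\mapsto\lambda^\theta=\sum_i\binom{\theta}{i}\tau^i.
\]
As $\Gamma$ is the semidirect product of these two groups, its distribution algebra is $\cD=\cP\otimes\cC$. A graded $\cP$-module concentrated in degrees divisible by $e$ is a $\cD$-module, with $\lambda$ acting in degree $em$ by $\lambda^m$.

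For $f\in\Gamma^*(\Lambda)$, write $f/f_0=x+\sum a_\nu x^{p^\nu}$, and put
\[
[f]=\sum_Ia^It^{-|I|}P(I)\in\cR_0\otimes\Lambda.
\]
Let $\wp(x)=x-x^p$.

\begin{lemma}\label{lem:iso}\mbox{}
\begin{enumerate}
\item The assignment $f\mapsto[f]$ identifies $\cR_0$ with the distribution algebra of $\Gamma^*$. On $(N\hot\K)^k$, the element $[f]$ acts as $f$ acts on the part of $\Sigma^{-k}N$ in degrees divisible by $e$.
\item There is an isomorphism $\Gamma^*\to\Gamma$, $f\mapsto\bar f$, characterized by $\wp\circ f=\bar f\circ\wp$. It preserves the coefficient $f_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $f\mapsto g=f/f_0$ is a bijection $\Gamma^*\to\Gamma_1$, with inverse $g\mapsto g/g(1)$. So the $a_\nu$ are coordinates on $\Gamma^*$, and $f\mapsto[f]$ identifies $\cR_0$ with the distributions as a vector space. By the Cartan formula, $[f]$ acts diagonally on tensor products over $\K$, and
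\begin{equation}\label{eq:ft}
[f]t=g(1)t=f_0^{-1}t.
\end{equation}
For $y\in N^m$, it therefore sends $y\otimes t^{(k-m)/e}$ to $f_0^{(m-k)/e}\,g\cdot y$. This is the action of $f=gf_0$ on $\Sigma^{-k}N$. Since $\cR_0$ acts faithfully on $(\cP\hot\K)^0$, the assignment is multiplicative. This proves (1).

Division with remainder shows that each $f\in\Gamma^*$ is uniquely of the form $x+h(\wp(x))$, with $h$ an additive polynomial with nilpotent coefficients. Then $\bar f=x+h-h^p$. The map $h\mapsto h-h^p$ is a bijection, with inverse $h\mapsto\sum_\nu h^{p^\nu}$. The characterizing equation shows that $f\mapsto\bar f$ is a homomorphism and that it preserves $f_0$.
\end{proof}

We thus have $\cR_0\cong\cD$, and in particular $\cC$ acts on each degree of any $\cR$-module. The element of $\Gamma^*$ which corresponds to $\lambda=1+\tau$ is
\begin{equation}\label{eq:m}
m_\lambda(x)=x+\sum_{\nu\geq0}\tau^{p^\nu}\wp(x)^{p^\nu}
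=\lambda x+\sum_{\nu\geq1}\big(\tau^{p^\nu}-\tau^{p^{\nu-1}}\big)x^{p^\nu}.
\end{equation}
We say that $y$ has \emph{weight} $j$ if $[m_\lambda]y=\lambda^jy$. Weights add in tensor products over $\K$, and $t$ has weight $-1$ by \eqref{eq:ft}.

Write $s(i)$ for the sum of the base $p$ digits of $i$.

\begin{lemma}\label{lem:torus}\mbox{}
\begin{enumerate}
\item On $(N\hot\K)^k$, a function $\varphi\in\cC$ acts as $\wp\,\bar\varphi\,\wp^{-1}$. Here $\wp=\sum(-1)^iP^i$ is an order preserving automorphism, and $\bar\varphi$ multiplies $N^m$ by $\varphi((m-k)/e)$.
\item For $\theta_0\in\Z$, the function $\binom{\theta-\theta_0}{i}$ is a linear combination in $\cR_0$ of elements $t^{-|I|}P(I)$ with $|I|\leq pi-s(i)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The action of $\Gamma_1$ on $\prod N^m$ extends to all additive power series with leading term $x$. The series $\wp$ acts by $\sum(-1)^iP^i$. So (1) is the identity $\wp\circ m_\lambda=\lambda\wp$.

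The function in (2) is the coefficient of $\tau^i$ in $\lambda^{-\theta_0}[m_\lambda]$. By \eqref{eq:m}, the coordinate $a_\nu$ of $m_\lambda$ is divisible by $\tau^{p^{\nu-1}}$. Hence only sequences $I$ with $i'=\sum i_\nu p^{\nu-1}\leq i$ occur. For these,
\[
|I|=pi'-\sum i_\nu\leq pi'-s(i')\leq pi-s(i).\qedhere
\]
\end{proof}

The weight vectors $\wp y$ are total Steenrod powers, the basis underlying the Singer construction \cite{Singer}, \cite{AGM}. For us the point is the saving of $s(i)$ in part (2), since negative integers have infinitely many non-zero digits.

\begin{prop}\label{prop:gain}
Let $b$ be a graded module over $\cP$ and $\F_p[t]$ satisfying the Cartan formula, and let $r\colon b[t^{-1}]\to N\hot\K$ be $\cR$-linear. Let $x\in b^w$, and let $j$ and $n$ be integers with $w+ej<n\leq\ord r(x)$. Then there is a constant $C$ with the following property. For all large $\ell$, there are $\varphi\in\cC$ and $x'\in b^{w'}$ such that
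\begin{enumerate}
\item $\varphi(j)=1$, and $x'$ equals a power of $t$ times $\varphi x$ in $b[t^{-1}]$;
\item $w'\leq w+ep^{\ell+1}$;
\item $\ord r(x')-w'/p\geq\frac{p-1}{p}\ell-C$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\theta_0=\lceil(n-w)/e\rceil$, so that $j<\theta_0$. Take
\[
i=p^\ell-(\theta_0-j)\quad\text{and}\quad\varphi(\theta)=\binom{\theta-\theta_0}{i}.
\]
Since $j-\theta_0\equiv i$ modulo $p^\ell$, Lucas' theorem gives $\varphi(j)=1$. By Lemma~\ref{lem:torus}(2), the element $t^{pi-s(i)}\varphi x$ comes from a class $x'\in b^{w'}$, where $w'=w+e(pi-s(i))$.

The function $\varphi$ vanishes on the integers $\theta_0\leq\theta<\theta_0+i$. So Lemma~\ref{lem:torus}(1) gives $\ord r(x')\geq n+ei$, and hence
\[
\ord r(x')-\frac{w'}{p}\geq n-\frac wp+\frac{e\,s(i)}{p}.
\]
All but a bounded number of the $\ell$ digits of $i$ are equal to $p-1$.
\end{proof}

\subsection{Weights and $\Tor$}
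For an integer $j$, let $\F_p(j)$ be the $\cC$-module given by evaluation at $j$. Every $\cC$-module is flat, since $\varphi^p=\varphi$ for all $\varphi\in\cC$.

\begin{defn}
For an $\cR$-module $M$, put $M^k_j=\F_p(j)\otimes_\cC M^k$. We write $M\geq n$ if $M^k_j=0$ for all integers $j$ and $k$ with $k+ej<n$.
\end{defn}

This condition passes to sums and subquotients. Multiplication by $t$ gives $M^k_j\cong M^{k+e}_{j-1}$, and the image of $x$ in $M^k_j$ vanishes if $\varphi x=0$ for some $\varphi$ with $\varphi(j)=1$.

\begin{prop}\label{prop:TorP}
If $M\geq n$, then $\Tor^\cP_{s,k}(\F_p,M)=0$ for $k<n+e(s-1)$.
\end{prop}
\begin{proof}
Let $\omega$ be the degree zero part of $\F_p\otimes_\cP\cR$, a one-dimensional right $\cR_0$-module. The algebra $\cR$ is free over $\cP$, and it is obtained from $\cR_0$ by adjoining the unit $t$. Hence
\[
\Tor^\cP_{s,k}(\F_p,M)\cong\Tor^{\cR_0}_s(\omega,M^k).
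\]
We have $P^it^{-1-(p-1)i}=\pm\binom{pi}{i}t^{-1}=0$ for $i>0$, so $\omega\otimes_{\cR_0}\K^{-e}\neq0$. Thus $\omega$ is the character by which $\cR_0$ acts on $t^{-1}$, namely $f\mapsto f_0$. As a $\cD$-module, it is trivial on $\Gamma_1$ and has weight $1$.

Take a minimal graded free resolution $F_\bullet$ of the right $\cP$-module $\F_p$. The generators of $F_s$ lie in degrees $ed$ with $d\geq s$. Letting $\lambda$ act in degree $ed$ by $\lambda^{1-d}$ makes $F_\bullet$ a resolution of $\omega$ by right $\cD$-modules. The summand on a generator of degree $ed$ is $\F_p(1-d)\otimes_\cC\cD$, which is flat. Therefore our $\Tor$ group is a subquotient of a sum of groups $M^k_{1-d}$ with $d\geq s$, and these vanish in the stated range.
\end{proof}

\begin{prop}\label{prop:TorA}
Let $M$ be a graded module over $\cA$ and over the Tate cohomology of $C_p$, satisfying the Cartan formula. If $M\geq n$, then $\Tor^\cA_{s,k}(\F_p,M)=0$ for $k-s<n-e$.
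\end{prop}
\begin{proof}
For $p=2$ this is Proposition~\ref{prop:TorP}, so let $p$ be odd. Let $E$ be the exterior algebra on the span $U$ of the Milnor primitives $Q_\nu$. There is a Cartan--Eilenberg spectral sequence
\[
\Tor^\cP_a\big(\F_p,\Tor^E_b(\F_p,M)\big)\Longrightarrow\Tor^\cA_{a+b}(\F_p,M).
\]
The $Q_\nu$ commute with $t$, so $\Tor^E_b(\F_p,M)$ is an $\cR$-module. By Proposition~\ref{prop:TorP}, it suffices to show that it is $\geq n+b$.

These groups are the homology of the Koszul complex, whose $b$th term is the module of symmetric tensors in $U^{\otimes b}\otimes M$. The algebra $\cP$ acts on $U$ by conjugation. Sending $Q_\nu$ to $x^{p^\nu}$ identifies $U$, up to a shift by one, with a $\cP$-submodule of $\F_p[x]$, where $|x|=2$. Evaluation on $u$ is an $\cR$-linear map $U\otimes\K\to\K$ of degree one which sends $Q_\nu$ to $t^{p^\nu}$. Its kernel $U'$ has the $\K$-basis
\[
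v_\nu=(x^p-t^{p-1}x)^{p^\nu},\qquad\nu\geq0.
\]
The element $v_\nu$ has degree $2p^{\nu+1}-1$. By Lemma~\ref{lem:iso}(1) and the identity $\wp\circ m_\lambda=\lambda\wp$, it has weight $p^\nu-p^{\nu+1}$. So its degree plus twice its weight is $2p^\nu-1\geq1$.

The elements of $U'$ anticommute with $u$, so they preserve the $\cR$-submodule $uM$. Since $Q_0u+uQ_0=t$ is invertible, we have $M=uM\oplus Q_0uM$, and $Q_0$ is injective on $uM$. Thus $M$ is induced from the module $uM$ over the exterior $\K$-algebra on $U'$. By change of rings, the Koszul complex is quasi-isomorphic to its subcomplex of symmetric tensors in $(U')^{\otimes b}\otimes uM$, with tensor products taken over $\K$. This is a subcomplex of $\cR$-modules. We have $uM\geq n$, and both degrees and weights add, so its $b$th term is $\geq n+b$.
\end{proof}

\section{The Segal conjecture}\label{sec:Segal}

\subsection{The group of order $p$}
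Let $Z=C_p$, and let $X$ be a $Z$-spectrum of finite type. Put
\[
b^*(X)=H^*(X_{hZ})\quad\text{and}\quad M(X)=b^*(X)[t^{-1}].
\]
Let $N(X)$ be $H^*(\Phi^ZX)$ if $p=2$, and $H^*(\Phi^ZX)\otimes E(u)$ if $p$ is odd. With $T=\tilde EZ\wedge F(EZ_+,H)$, the map $F(EZ_+,H)\to T$ induces an $\cR$-linear map
\[
r\colon M(X)\to[X,T]^*_Z\cong[\Phi^ZX,H\F_p^{tZ}]^*\cong N(X)\hot\K.
\]
The last isomorphism is the limit of the K\"unneth isomorphisms for the skeleta of $\Phi^ZX$. For a suspension spectrum, $r$ is restriction to the fixed set.

\begin{defn}
A non-decreasing function $\kappa$ is a \emph{bound} for $X$ if every $x\in b^w(X)$ with $\ord r(x)>w/p+\kappa(w)$ is killed by a power of $t$.
\end{defn}

\begin{lemma}\label{lem:bound}
Suppose that $H\wedge X\simeq\bigvee A_\alpha$, where each $A_\alpha$ is a finite $H$-module. Suppose that the underlying spectrum of $A_\alpha$ is $w_\alpha$-connective, that $\Phi^ZA_\alpha$ is built from $\Phi^ZH$-cells of dimension at most $m_\alpha$, and that only finitely many $w_\alpha$ lie below any given integer. Then
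\[
\kappa(w)=1+\max\big(\{0\}\cup\{m_\alpha-w_\alpha/p\mid w_\alpha\leq w\}\big)
\]
is a bound for $X$. For each $k$, the function $\kappa$ plus a suitable constant is a bound for $X/X^{(k)}$.
\end{lemma}
\begin{proof}
The functor $b^*$ and the map $r$ extend to $H$-modules, by taking $H$-module maps into $F(EZ_+,H)$ and $T$. As $T$ is obtained from $F(EZ_+,H)$ by inverting $t$, the kernel of $r$ on $b^*(A_\alpha)$ consists of $t$-power torsion.

A class $x\in b^w(X)$ has components only on the finitely many $A_\alpha$ with $w_\alpha\leq w$. Fix one of these, and suppose $\ord r(x)>w/p+\kappa(w)$. Then $\ord r(x)>m_\alpha+1$, so $r(x)$ vanishes on the $m_\alpha$-skeleton of $\Phi^ZX$. Since $\Phi^ZH$ is connective, the map $\Phi^ZA_\alpha\to\Phi^ZH\wedge\Phi^ZX$ factors through the smash product of $\Phi^ZH$ with this skeleton. So $r(x)$ vanishes on $A_\alpha$, and the component of $x$ there is torsion.

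For the last statement, the map $H\wedge X^{(k)}\to\bigvee A_\alpha$ factors through finitely many summands. Passing to the cofiber replaces these by a single finite module and leaves the rest unchanged.
\end{proof}

The block $H\wedge S^{n\rho_Z}\wedge Y$ has $w_\alpha=pn$ and $m_\alpha=n+\dim Y$. So if $X$ is nearly pure, then $\kappa(w)=o(\log w)$, and if $X$ is asymptotically pure, then $\kappa(w)=o(w)$.

\begin{theorem}\label{thm:Cp}
If $X$ is as in Lemma~\ref{lem:bound} and
\[
\tfrac{p-1}{p}\log_pw-\kappa(w)\longrightarrow\infty,
\]
then $X$ is cofree. In particular, nearly pure $C_p$-spectra are cofree.
\end{theorem}
\begin{proof}
We must show that $\Phi^ZX\to X^{tZ}$ is a $p$-adic equivalence. This holds for the finite spectra $X^{(k)}$, by Lin and Gunawardena \cite{Lin}, \cite{Gun}. So the $p$-completed cofiber of our map is the same as that for $X'=X/X^{(k)}$. The spectrum $\Phi^ZX'$ is $k$-connected, and it suffices to show that the connectivity of $(X'^{tZ})^\wedge_p$ tends to infinity with $k$.

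We claim that $M(X')\geq k+1$. Let $x\in b^w(X')$, and let $j$ be an integer with $w+ej<k+1$. We have $\ord r(x)\geq k+1$, so Proposition~\ref{prop:gain} applies. For large $\ell$, our hypothesis on $\kappa$ and Lemma~\ref{lem:bound} show that the class $x'$ it produces is torsion. Hence $\varphi x=0$ in $M(X')$ for some $\varphi$ with $\varphi(j)=1$. Every element of $M(X')$ is a power of $t$ times such an $x$, so the claim follows.

Now $\Sigma^{-1}X'^{tZ}$ is the homotopy limit over $i$ of the spectra $(S^{-i\chi}\wedge X')_{hZ}$ \cite[\S16]{GM}. These are bounded below and of finite type, and the colimit of their cohomology groups is $M(X')$. For such a tower, the limit of the Adams spectral sequences has the form
\[
\Ext_\cA^{s,m}(M(X'),\F_p)\Longrightarrow\pi_{m-s}(\Sigma^{-1}X'^{tZ})^\wedge_p
\]
and converges strongly \cite[7.1]{CMP}, \cite[\S2.1]{LNR}. These $\Ext$ groups are dual to the groups $\Tor^\cA_{s,m}(\F_p,M(X'))$. By Proposition~\ref{prop:TorA}, they vanish for $m-s<k-1$.
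\end{proof}

\subsection{General $p$-groups}

\begin{theorem}\label{thm:Segal}
Every nearly pure $G$-spectrum $X$ is cofree.
\end{theorem}
\begin{proof}
We induct on $|G|$, the trivial group being clear. Restrictions of $X$ are nearly pure, so we need only show that $X^G\to X^{hG}$ is a $p$-adic equivalence. Choose a central subgroup $Z$ of order $p$, with quotient $Q$. The map factors as
\[
X^G=(X^Z)^Q\longrightarrow(X^Z)^{hQ}\longrightarrow(X^{hZ})^{hQ}=X^{hG}.
\]
The second arrow is a $p$-adic equivalence by Theorem~\ref{thm:Cp}. The outer terms of \eqref{eq:sep} are nearly pure $Q$-spectra, by Theorem~\ref{thm:orbits} and Proposition~\ref{prop:closure}. By induction they are cofree. Hence $X^Z$ is cofree, and the first arrow is a $p$-adic equivalence as well.
\end{proof}

Taking $X=S^0$ gives Carlsson's theorem for $p$-groups. Proposition~\ref{prop:closure} supplies many more cases.

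\begin{cor}
If $K\subset G$ and $X$ is a nearly pure $K$-spectrum, then $N_K^GX$ is cofree. The same holds for any finite smash product of such norms.
\end{cor}

This includes $N_e^GX$ for every $X$ of finite type, and $N_{C_2}^GMU_\R$ for every $2$-group $G$ and every subgroup of order two. We can also return to the towers with which we began. The slice tower converges, and its underlying tower is the Postnikov tower \cite[\S2]{Primer}. So we have the following.

\begin{cor}
If $X$ is nearly pure, then the map from the slice tower $\{P^nX\}$ to the tower $\{F(EG_+,\tau_{\leq n}X)\}$ is a $p$-adic equivalence on limits. The slice tower of $X^\wedge_p$ depends only on the underlying spectrum with its $G$-action.
\end{cor}

\subsection{An example}
We now show that the logarithm is necessary. Let $G=C_2$ and $\rho=\rho_G$. For a set $S$ of positive integers, form the $MU_\R$-module
\[
X_S=BP_\R/(\bar v_k\mid k\in S).
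\]
When $S$ consists of all positive integers, this is $H\underline{\Z}_{(2)}$ \cite{HK}. That spectrum is not cofree, since its homotopy fixed points have $\pi_{-2}=\Z/2$.

Each $\bar v_k$ maps to zero in $\pi_{*\rho}(H\wedge MU_\R)\cong H_*(MU)$. Therefore
\[
H\wedge X_S\simeq H\wedge BP_\R\wedge\bigwedge_{k\in S}\big(S^0\vee S^{(2^k-1)\rho+1}\big).
\]
This is a wedge of modules $H\wedge S^{n\rho}\wedge S^j$, in which $j$ is the size of a finite set $I\subset S$ and $n\geq\sum_{k\in I}(2^k-1)$. In particular, the error is at most $\log_2(n+1)$.

\begin{prop}
The spectrum $X_S$ is cofree if and only if infinitely many positive integers lie outside $S$.
\end{prop}
\begin{proof}
In Lemma~\ref{lem:bound}, we take $w_\alpha=2n+j$ and $m_\alpha=n+j$. This gives
\[
\kappa(w)\leq1+\tfrac12\,\#\{k\in S\mid k\leq\log_2w\}.
\]
If the complement of $S$ is infinite, then Theorem~\ref{thm:Cp} applies. If it is finite, then $H\underline{\Z}_{(2)}$ is built from finitely many representation suspensions of $X_S$, so $X_S$ cannot be cofree.
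\end{proof}

So the hypothesis of Theorem~\ref{thm:Cp} is exactly right for this family. Moreover, for any $2$-group $G\supset C_2$, the spectrum $G_+\wedge_{C_2}H\underline{\Z}_{(2)}$ has error $O(\log n)$ and is not cofree. This completes the proof of Theorem~\ref{thm:A}.

\section{The Sullivan conjecture}\label{sec:Sullivan}

For spaces, the top Steenrod operations amplify a logarithmic error into a linear one. Let $Z=C_p$. We use the following results of Lannes \cite[Chapter 4]{Lannes}. The functor $J\mapsto H^*(BZ)\otimes J$, from unstable $\cA$-modules to unstable $H^*(BZ)$-$\cA$-modules, has a left adjoint $\Fix$. It is exact and commutes with suspension. For a $Z$-CW complex $Y$, restriction is adjoint to a map
\begin{equation}\label{eq:Fix}
\Fix H^*(Y_{hZ})\to H^*(Y^Z),
\end{equation}
which is an isomorphism if $Y$ is finite. If $H^*Y$ and $H^*Y^Z$ have finite type and \eqref{eq:Fix} is an isomorphism, then $(Y^Z)^\wedge_p\to(Y^\wedge_p)^{hZ}$ is a weak equivalence.

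\begin{prop}\label{prop:Fix}
If $Y$ is an asymptotically pure $Z$-CW complex with finitely many cells in each dimension, then \eqref{eq:Fix} is an isomorphism.
\end{prop}
\begin{proof}
Let $b=b^*(\Sigma^\infty Y/Y^{(k)})$. By exactness and the finite case, it suffices to show that $\Fix b$ vanishes in degrees $m<k$. The dual of $(\Fix b)^m$ is the group of unstable module maps from $\Fix b$ to the Brown--Gitler module $J(m)$, which is finite and concentrated in degrees at most $m$. So suppose that
\[
f\colon b\to H^*(BZ)\otimes J(m)=J\otimes\F_p[t]
\]
is a non-zero map. Here $J=J(m)$ for $p=2$, and $J=J(m)\otimes E(u)$ for $p$ odd. In both cases $J$ lies in degrees at most $m+1$.

For $x\in b^w$, write $\delta(x)=\ord r(x)-w/p$. The target of $f$ has no $t$-torsion. So by Lemma~\ref{lem:bound}, there is a non-decreasing function $\kappa(w)=o(w)$ such that
\begin{equation}\label{eq:delta}
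f(x)\neq0\quad\Longrightarrow\quad\delta(x)\leq\kappa(w).
\end{equation}

We first find a class $x$ with $f(x)\neq0$ and $\delta(x)>m+1$. Start with any $x_0\in b^{w_0}$ such that $f(x_0)\neq0$. By Lemma~\ref{lem:torus}(1), the group $(J\otimes\K)^{w_0}$ is a sum of weight spaces, with integer weights $j$ satisfying $w_0+ej\leq m+1$. Choose a weight $j$ in which $f(x_0)$ has a non-zero component. Then $f(\varphi x_0)=\varphi f(x_0)\neq0$ whenever $\varphi(j)=1$. Since $\ord r(x_0)\geq k+1>m+1$, Proposition~\ref{prop:gain} provides the required class.

Now let $x\in b^w$ be any class with $f(x)\neq0$. Let $z\otimes t^a$ be the non-zero term of $f(x)$ for which $|z|$ is least, so that $w-m-1\leq ea\leq w$. Then $f(P^ax)$ has the term $z\otimes t^{pa}$, so it is non-zero. The degree of $P^ax$ is at most $pw$.

As we are dealing with spaces, $r(x)$ is a sum of terms $y\otimes t^i$ with $i\geq0$ and $|y|+ei=w$. We have $P^lt^i=0$ for $l>i$. So the terms of $P^a(y\otimes t^i)$ have order at least
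\[
|y|+e(p-1)(a-i)\geq p|y|-(p-1)(m+1).
\]
It follows that
\[
\delta(P^ax)-(m+1)\geq p\big(\delta(x)-(m+1)\big).
\]
Iterating $\nu$ times from the class found above, we get classes with non-zero image under $f$, of degree $O(p^\nu)$, and with $\delta\geq\epsilon p^\nu$ for a fixed $\epsilon>0$. This contradicts \eqref{eq:delta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We induct on $|G|$. Let $Z$ be a central subgroup of order $p$, with quotient $Q$. By Proposition~\ref{prop:closure}, the $Z$-space $Y$ and the $Q$-space $Y^Z$ are asymptotically pure. In the composite
\[
(Y^G)^\wedge_p\longrightarrow\big((Y^Z)^\wedge_p\big)^{hQ}\longrightarrow\big((Y^\wedge_p)^{hZ}\big)^{hQ}=(Y^\wedge_p)^{hG},
\]
the first arrow is a weak equivalence by induction. The second is one by Proposition~\ref{prop:Fix} and Lannes' theorem.
\end{proof}

For a conjugation space, the Borel cohomology is the value of the functor $R_1$ of Lannes--Zarati \cite{LZ} on the cohomology of the fixed set, so that case of Proposition~\ref{prop:Fix} also follows from their work. Some hypothesis on $Y$ is certainly needed: for $Z$ acting trivially on $BZ$, the homotopy fixed points have $p$ components.

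\section{Past the edge of the map}\label{sec:Questions}

We close with what we have not proved. We assumed finite type throughout, in order to use the limit of Adams spectral sequences. For norms from the trivial group, Nikolaus \cite{Nik} removes this assumption, and we expect that it can be removed from Theorem~\ref{thm:A} too.

Our examples show that the logarithm in Theorem~\ref{thm:A} is necessary for $2$-groups. We have not constructed odd primary examples, and we do not know the best constant in front of the logarithm for a group of order greater than two. We also do not claim that the sublinear error in Theorem~\ref{thm:B} is optimal.

Finally, our results concern only the limits of the slice and Postnikov towers. Given a non-zero class in the $p$-completed homotopy of a nearly pure spectrum $X$, one would like to know at which stage of the tower $\{F(EG_+,\tau_{\leq n}X)\}$ it is first seen. Proposition~\ref{prop:gain} is effective, but the passage through the Adams spectral sequence loses this control. Even for the sphere, we do not know whether there is a polynomial bound for every $p$-group.

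\end{document}
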